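\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\rd}{{\rm d}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\title[Singularities of the Hartree-Fock and boson star equations]{The Singularities of Stellar Collapse in the Hartree-Fock and Boson Star Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider finite time blow-up solutions of the pseudo-relativistic Hartree-Fock, Hartree and boson star equations, with no assumption on their size or symmetry. We prove that the collapse takes place at finitely many points, that each of them absorbs at least the Chandrasekhar mass, and that away from them the solution converges locally in every Sobolev norm which is finite initially. For boson stars this settles the large data blow-up conjecture of Lenzmann and Lewin, previously known for radial solutions. We also show that the number of points is arbitrary and that, for fermions, the collapsed mass is not quantized: its possible values are dense above the Chandrasekhar mass. The main tool is a local energy inequality which holds regardless of the kinetic energy outside the region considered.
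\end{abstract}

\maketitle

\section{Introduction}

In Chandrasekhar's theory \cite{chandra}, a white dwarf is supported against its own weight by the degeneracy pressure of relativistic electrons. The simplest microscopic model for this balance is, in units with $\hbar=c=1$, the Hamiltonian
\begin{equation}\label{eq:ham}
H_N=\sum_{j=1}^N\sqrt{-\Delta_{x_j}+m^2}-\kappa\sum_{i<j}\frac1{|x_i-x_j|}
\end{equation}
on $\bigwedge^NL^2(\bR^3)$, with $m\ge0$ and $\kappa>0$. Lieb and Thirring \cite{LT} and Lieb and Yau \cite{LY} showed that \eqref{eq:ham} is unbounded from below once $N$ exceeds a critical number of order $\kappa^{-3/2}$.

The motion of the star is described, in the mean field approximation, by orbitals $\psi_1,\dots,\psi_n$ which solve
\begin{equation}\label{eq:HF}
i\partial_t\psi_j=\sqrt{-\Delta+m^2}\,\psi_j-\kappa\sum_{l=1}^n\Big(\frac1{|\cdot|}*|\psi_l|^2\Big)\psi_j+\sigma\kappa\sum_{l=1}^n\Big(\frac1{|\cdot|}*\psi_j\overline\psi_l\Big)\psi_l .
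\end{equation}
For $\sigma=1$ this is the Hartree-Fock equation, and for $\sigma=0$ the Hartree equation. Orthonormal orbitals represent a Slater determinant. The case $\sigma=0$, $n=1$, with an orbital of arbitrary norm, is the boson star equation. To cover all three models we impose no normalization. We write $Q=\sum_j|\psi_j\ra\la\psi_j|$ and $\rho(x)=Q(x,x)$, and call $N=\tr Q$ the mass. With $p=-i\nabla$ and $\omega=\sqrt{p^2+m^2}$, the conserved energy is $\cE(Q)=\tr\omega Q-\kappa D(Q)$, where
\[
D(Q)=\frac12\int\rd x\rd y\,\frac{W(x,y)}{|x-y|},\qquad W(x,y)=\rho(x)\rho(y)-\sigma|Q(x,y)|^2\ge0 .
\]
We put $K(Q)=\tr|p|Q$ and define, for $\theta>0$,
\begin{equation}\label{eq:Mc}
M_c(\theta)=\inf\{\tr Q:\ 0\le Q\le\theta,\ K(Q)<\kappa D(Q)\}.
\end{equation}
Here and below, all density matrices have finite rank and finite kinetic energy. By scaling, $M_c(\theta)$ is the mass above which $\cE$ is unbounded from below under the constraint $Q\le\theta$. The Pauli principle corresponds to $\theta=1$, and $M_c(1)$ is the Chandrasekhar mass of the model; see \cite{LL1}. For $\sigma=0$, let $M_b$ be the infimum in \eqref{eq:Mc} taken over all $Q\geq 0$ of rank one. This is the critical mass of a boson star. Since $K(Q)\ge\la\sqrt\rho,|p|\sqrt\rho\ra$, we then have $M_c(\theta)\ge M_b$, with equality for $\theta>M_b$.

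\medskip

Fr\"ohlich and Lenzmann proved that spherically symmetric data of negative energy blow up in finite time for the boson star equation \cite{FL1} and for the Hartree equation \cite{FL2}. Hainzl and Schlein \cite{HS} included the exchange term, and their result was generalized in \cite{HLLS}. These proofs proceed by contradiction and do not show what the star turns into. One would like to know where the singularity is located, how much mass it absorbs, and what happens to the rest of the star.

For the mass critical nonlinear Schr\"odinger equation, Merle and Rapha\"el \cite{MR} conjectured that every finite time blow-up solution concentrates at finitely many points, each carrying at least the critical mass, and converges strongly in $L^2$ away from them. Lenzmann and Lewin \cite{LL2} formulated the corresponding \emph{large data blow-up conjecture} for boson stars. For general data they proved that the solution and its density have unique weak limits, and that the limiting measure has at least one atom of critical size. They obtained the full conjecture for radial solutions, and they discussed extensions to other models of collapse. Without symmetry, these results leave open whether further mass can concentrate on a curve, on a surface, or at infinitely many points. More precise information is available for the one-dimensional half-wave equation \cite{Park,KKP}, but it concerns even solutions with mass close to the critical one.

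\medskip

In the present paper we prove the conjecture for all finite energy solutions of \eqref{eq:HF}, and we show in addition that no regularity is lost away from the collapse points (Theorem \ref{thm:main}). We then ask which singularities occur (Theorem \ref{thm:conv}). Any number of points is possible, as for the Schr\"odinger equation \cite{Merle}. For Slater determinants, the masses absorbed by a point turn out to be dense in $[M_c(1),\infty)$, and an arbitrarily heavy star can lose all but a fraction $4\kappa$ of its particles to a single point. In the fluid model of white dwarfs, total collapse for an interval of masses above the Chandrasekhar mass was recently obtained by Chen and Lin \cite{CL}.

\medskip

Our strategy is to show that the kinetic energy stays bounded near every point at which less than the critical mass concentrates. Statements of this type are familiar from geometric flows \cite{Struwe}, and we prove ours with the shrinking cones of hyperbolic theory. The difficulty is that $\omega$, the direct term and the exchange term are all nonlocal, while the kinetic energy diverges elsewhere at an unknown rate. The new ingredient is an estimate of the energy flux through a shell in terms of the kinetic energy in that same shell. All nonlocal remainders are controlled by the conserved mass alone.

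\section{The main result and its proof}

We collect the orbitals in a column vector $u=(\psi_1,\dots,\psi_n)$, so that $\rho=|u|^2$. Then \eqref{eq:HF} reads
\begin{equation}\label{eq:u}
i\partial_tu=\omega u-\kappa\Phi u,\qquad\Phi=\frac1{|\cdot|}*a,\qquad a(y)=\rho(y)-\sigma u(y)u(y)^* .
\end{equation}
The matrix $a(y)$ is Hermitian, $0\le a\le\rho$, and $W(x,y)=u(x)^*a(y)u(x)=W(y,x)$. If $Q_v$ is the density matrix built from a vector $v$, we write $K(v)$, $D(v)$, $\cE(v)$ for $K(Q_v)$, $D(Q_v)$, $\cE(Q_v)$, and $P(v)=\la v,pv\ra$. The open ball with centre $x$ and radius $r$ is $B(x,r)$, and $B_r=B(0,r)$. The Cauchy theory is as follows.

\begin{theorem}[Local Well-Posedness, \cite{Len,FL2,HLLS}]\label{thm:loc}
Let $s\ge1/2$ and $u_0\in H^s(\bR^3;\bC^n)$. Then \eqref{eq:u} has a unique maximal solution $u\in C([0,T);H^s)\cap C^1([0,T);H^{s-1})$, and $T$ does not depend on $s$. The energy and the scalar products $\la\psi_j,\psi_l\ra$ are conserved. The time $T$ is lower semicontinuous in $u_0$, and on compact subintervals of $[0,T)$ the solution depends continuously on $u_0$. If $T<\infty$, then $K(u_t)\to\infty$ as $t\to T^-$.
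\end{theorem}

In particular $\|Q_t\|$ is conserved. We will repeatedly use the inequalities of Hardy and Kato,
\begin{equation}\label{eq:kato}
|x-y|^{-2}\le4p^2,\qquad|x-y|^{-1}\le\frac\pi2|p|\qquad(y\in\bR^3),
\end{equation}
where $\pi/2$ is optimal \cite{Herbst}, and Calder\'on's commutator estimate
\begin{equation}\label{eq:cald}
\|[\omega,h]\|\le C\|\nabla h\|_\infty
\end{equation}
for Lipschitz functions $h$; see \cite{Stein,FL1,HS}. Kato's inequality implies
\begin{equation}\label{eq:DK}
D(Q)\le\frac\pi4(\tr Q)\,K(Q).
\end{equation}
By Hardy's inequality and interpolation, a bounded function $\nu$ which satisfies
\begin{equation}\label{eq:mult}
|\nabla\nu(x)|\le C|x-y|^{-1}\quad\text{for some }y
\end{equation}
is a bounded multiplier on $H^{1/2}$ and on $\dot H^{1/2}$, uniformly in $y$.

We need four preliminary lemmas. The first passes from local to global bounds on the potential energy.

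\begin{lemma}\label{lm:ims}
Let $0<\alpha<\alpha'$ and $\tr Q\le N$. Suppose that $\kappa D(\chi Q\chi)\le\alpha K(\chi Q\chi)$ for every smooth $0\le\chi\le1$ supported in some ball of radius $\lambda$. Then
\[
\kappa D(Q)\le\alpha'K(Q)+C/\lambda,
\]
where $C$ depends only on $\alpha,\alpha',\kappa$ and $N$.
\end{lemma}

\begin{proof}
By scaling we may take $\lambda=1$. Choose $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $0<\alpha\int\chi^2\le\alpha'\int\chi^4$, and let $\chi_z=\chi(\cdot-z)$. Then
\[
\int\rd z\,\chi_z^2(x)\chi_z^2(y)\ge\int\chi^4-C|x-y|,\qquad\int\rd z\,\chi_z|p|\chi_z\le|p|\int\chi^2+C .
\]
The second bound holds because its left side is the Fourier multiplier $|\cdot|*|\hat\chi|^2$. It remains to integrate the hypothesis for $\chi_z$ over $z$.
\end{proof}

The second lemma shows that the energy is coercive all the way up to the critical mass.

\begin{lemma}\label{lm:crit}
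{\rm(a)} For $M<M_c(\theta)$ there is $\eta\in(0,1)$ such that $\kappa D(Q)\le(1-\eta)K(Q)$ whenever $0\le Q\le\theta$ and $\tr Q\le M$.

{\rm(b)} The function $M_c$ is finite, nonincreasing and continuous on $(0,\infty)$. It is bounded below by $4/(\pi\kappa)$ and tends to infinity as $\theta\to0$.
\end{lemma}

\begin{proof}
(a) We use the classical device of binding an additional particle far away. Fix $0<\tau\le\theta/2$ with $M+\tau<M_c(\theta)$. We may assume $K(Q)=1$, by scaling, and $\kappa D(Q)\ge9/10$. By \eqref{eq:DK} and Lemma \ref{lm:ims} with $\alpha=3/4$ and $\alpha'=4/5$, there is $R=R(M,\kappa)$ such that, after a translation, $\kappa\int_{B_R}\rho\ge3/\pi$. Hence
\[
\kappa\int_{B_R}\rd y\,\frac{\rho(y)}{|x-y|}\ge\frac5{2\pi|x|}\qquad\text{on }\Omega=\{|x|>5R\}.
\]
Since $5/(2\pi)>2/\pi$, the form $|p|-5/(2\pi|x|)$ is negative on some function in $C_c^\infty(\bR^3\setminus\{0\})$. Widely separated dilates of this function are almost orthogonal in $\dot H^{1/2}$. We can therefore fix a subspace of $C_c^\infty(\Omega)$, of finite dimension larger than $2M/\theta$, on which the form is bounded above by some $-c_0<0$. It contains a unit vector $\ph$ orthogonal to all eigenvectors of $Q$ with eigenvalue larger than $\theta/2$. Then $Q'=Q+\tau|\ph\ra\la\ph|$ satisfies $Q'\le\theta$ and $\tr Q'<M_c(\theta)$. Because $|Q(x,y)|^2\le\rho(x)\rho(y)$,
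\[
\int\rd x\rd y\,\frac{|Q(x,y)\ph(x)\ph(y)|}{|x-y|}\le\int_{\Omega\times\Omega}\rd x\rd y\,\frac{|\ph(x)|^2\rho(y)}{|x-y|}.
\]
So the exchange interaction of $\ph$ with $Q$ is dominated by its direct interaction with the mass in $\Omega$. It follows that
\[
0\le K(Q')-\kappa D(Q')\le1-\kappa D(Q)-c_0\tau .
\]

(b) Monotonicity is clear, and the lower bound follows from \eqref{eq:DK}. Let $Q$ be $\theta$ times the projection onto the lowest $n$ Dirichlet modes of a cube. Then $K(Q)$ and, by \eqref{eq:kato}, the exchange energy are $O(n^{4/3})$, while the direct energy is at least of order $n^2$. Thus $M_c(\theta)<\infty$. Daubechies' inequality $K(Q)\ge c\,\theta^{-1/3}\int\rho^{4/3}$ \cite{Dau} and the Hardy-Littlewood-Sobolev bound $D(Q)\le C(\tr Q)^{2/3}\int\rho^{4/3}$ give $M_c(\theta)\ge c\,\kappa^{-3/2}\theta^{-1/2}$.

The strict inequality in \eqref{eq:Mc} survives multiplication of $Q$ by a number slightly less than one, so $M_c$ is continuous from the left. With $M$ and $\eta$ as in (a), applying (a) to $(1-\eta)Q$ shows that $M_c(\theta/(1-\eta))\ge M$. This gives continuity from the right.
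\end{proof}

Next we bound the speed at which mass is transported. For scalar $h$ this is the propagation estimate of \cite{LL2}. We also need matrix valued $h$, in which case the exchange term contributes.

\begin{lemma}\label{lm:speed}
Let $u$ be a solution of mass at most $N$. There is $C=C(N,n,\kappa,m)$ such that $\|\partial_tu\|_{H^{-1}}\le C$ and
\begin{equation}\label{eq:speed}
|\re\la\partial_tu,hu\ra|\le C\|\nabla h\|_\infty
\end{equation}
for every bounded Lipschitz function $h$ with values in the Hermitian $n\times n$ matrices.
\end{lemma}

\begin{proof}
By \eqref{eq:kato} and $0\le a\le\rho$, the operator $\Phi$ maps $H^1\to L^2$, $L^2\to H^{-1}$ and $H^{1/2}\to H^{-1/2}$, with norm at most $CN$. This gives the first claim. Next,
\[
2\re\la\partial_tu,hu\ra=\la u,i[\omega,h]u\ra-\kappa\la u,i[\Phi,h]u\ra .
\]
The first term is bounded by \eqref{eq:cald}. With $\pi_x=u(x)u(x)^*$, the antisymmetry of $[\pi_x,\pi_y]$ gives
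\[
\la u,[\Phi,h]u\ra=-\frac\sigma2\int\rd x\rd y\,\frac{\tr_{\bC^n}\big((h(x)-h(y))[\pi_x,\pi_y]\big)}{|x-y|},
\]
and this is at most $CN^2\|\nabla h\|_\infty$ in absolute value.
\end{proof}

The fourth lemma is the local energy inequality on which the paper rests. For $r>0$ fix a smooth real function $g_0$, supported in $[3r,4r]$, with $\int g_0^2=1$. Put
\[
\chi_0(s)=\Big(\int_s^\infty g_0^2\Big)^{1/2}.
\]
This function equals $1$ for $s\le3r$ and $0$ for $s\ge4r$. It is Lipschitz, being the square root of a nonnegative function with bounded second derivative.

\begin{lemma}[Local Energy Inequality]\label{lm:cone}
Given $r$ and $N$, there are $c,C>0$, depending also on $n,\kappa,m$ and $g_0$, with the following property. Let $u$ be a solution of mass at most $N$, let $0\le t_1\le t<T$ with $c(t-t_1)\le r$, and assume that
\begin{equation}\label{eq:thin}
\kappa\int_{r\le|x|\le5r}\rd x\,\rho_{t'}(x)\le\frac1\pi\qquad\text{for all }t'\in[t_1,t].
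\end{equation}
Then $v_t(x)=\chi_0(|x|+c(t-t_1))\,u_t(x)$ satisfies
\begin{equation}\label{eq:cone}
\cE(v_t)+\tfrac14|P(v_t)|\le\cE(v_{t_1})+\tfrac14|P(v_{t_1})|+\kappa Y_t+C,
\end{equation}
where
\[
Y_t=\int_{|x|\ge r}\rd x\int_{r\le|y|\le5r}\rd y\,\frac{|v_t(x)|^2\rho_t(y)}{|x-y|}.
\]
\end{lemma}

\begin{proof}
For a real weight $w$ and $e\in\bR^3$ with $|e|\le1/4$, define
\[
\cE^e_w(u)=\re\la wu,(\omega+e\cdot p)u\ra-\frac\kappa2\int\rd x\rd y\,w(x)\frac{W(x,y)}{|x-y|}.
\]
We use $w(x)=\chi_0^2(|x|+s)$ and $g(x)=g_0(|x|+s)$, with $0\le s\le r$. The function $g$ is supported in $2r\le|x|\le4r$, and $\nabla w=g^2\nu$ for a fixed vector field $\nu\in C_c^\infty$ which equals $-x/|x|$ on this shell. The central claim is that, for fixed $s$ and for smooth solutions,
\begin{equation}\label{eq:flux}
\Big|\frac{\rd}{\rd t}\cE_w^e(u)\Big|\le C_1\big(1+K(gu)\big),
\end{equation}
where $C_1$ is independent of $s$ and $e$, and depends on $u$ only through $N$.

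Write $\dot u=\partial_tu$. By the symmetry of $W$,
\[
\frac{\rd}{\rd t}\,\frac12\int\rd x\rd y\,w(x)\frac{W(x,y)}{|x-y|}=\re\int\rd x\rd y\,\frac{w(x)+w(y)}{|x-y|}\,\dot u(x)^*a(y)u(x).
\]
Since $\re\la\dot u,w(\omega-\kappa\Phi)u\ra=\re\la\dot u,iw\dot u\ra=0$, we obtain the identity
\begin{equation}\label{eq:id}
\frac{\rd}{\rd t}\cE_w^0(u)=\re\big\la\dot u,\big([\omega,w]+\kappa\Psi\big)u\big\ra,\qquad\Psi(x)=\int\rd y\,\frac{w(x)-w(y)}{|x-y|}\,a(y).
\end{equation}
We split each of the two operators into a part with a factor $g$ on both sides and a remainder.

Let $\omega_1=\sqrt{p^2+1}$. The difference $\omega-\omega_1$ maps $L^2$ to $H^1$. By the symbolic calculus, so do $[\omega_1,w]+i\nabla w\cdot p/\omega_1$ and $[p/\omega_1,g]$. Hence
\[
[\omega,w]=gS_1g+S_0,\qquad S_1=-i\nu\cdot p/\omega_1,
\]
where $S_1$ is bounded on $H^{1/2}$ and $S_0$ is bounded from $L^2$ to $H^1$. Similarly, $\Psi=gS_2g+h$ with
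\[
S_2(x)=\int\rd y\,\frac{\nu(x)\cdot(x-y)}{|x-y|}\,a(y),\qquad h(x)=\int\rd y\,\frac{w(x)-w(y)-\nabla w(x)\cdot(x-y)}{|x-y|}\,a(y).
\]
By \eqref{eq:mult}, $S_2$ is bounded on $H^{1/2}$ with norm at most $CN$. The numerator in the formula for $h$ is $O(|x-y|^2)$, and its gradient in $x$ is $O(|x-y|)$. So $h$ is bounded and Hermitian, and $\|\nabla h\|_\infty\le CN$. By \eqref{eq:speed}, the contribution of $h$ to \eqref{eq:id} is bounded by a constant.

For the other contributions, note that $ig\dot u=(\omega-\kappa\Phi)gu-[\omega,g]u$. By \eqref{eq:cald} and the proof of Lemma \ref{lm:speed}, both $F=\dot u$ and $F=p_ju$ satisfy
\[
\|F\|_{H^{-1}}\le C,\qquad\|gF\|_{H^{-1/2}}\le C\big(1+\|gu\|_{H^{1/2}}\big).
\]
Therefore
\begin{equation}\label{eq:F}
|\la F,[\omega,w]u\ra|+|\la F,gS_2gu\ra|\le C\big(1+K(gu)\big),
\end{equation}
which proves \eqref{eq:flux} for $e=0$. The local momentum obeys
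\[
\frac{\rd}{\rd t}\re\la wu,pu\ra=\re\la pu,i[\omega,w]u\ra-\frac\kappa2\int\rd x\rd y\,(w(x)-w(y))\frac{x-y}{|x-y|^3}W(x,y).
\]
The first term is covered by \eqref{eq:F}. In the second we use $|w(x)-w(y)|\le Cg(x)^2|x-y|+C|x-y|^2$ and Kato's inequality. This completes the proof of \eqref{eq:flux}.

By \eqref{eq:cald}, the kinetic part of $\cE^e_{g^2}(u)$ is at least $\frac34K(gu)-C$. In the potential part, the points $y$ with $r\le|y|\le5r$ contribute at most $\frac14K(gu)$, by \eqref{eq:kato} and \eqref{eq:thin}. All other $y$ are at distance at least $r$ from the support of $g$. Hence
\begin{equation}\label{eq:shell}
\cE_{g^2}^e(u)\ge\tfrac12K(gu)-C .
\end{equation}
Now let $s=c(t-t_1)$ with $c=2C_1$, so that $\partial_tw=-cg^2$. From \eqref{eq:flux},
\[
\cE^e_{w_t}(u_t)-\cE^e_{w_{t_1}}(u_{t_1})\le\int_{t_1}^t\rd t'\,\Big(C_1+C_1K(gu)-c\,\cE_{g^2}^e(u)\Big).
\]
By Theorem \ref{thm:loc} this inequality extends from smooth solutions to solutions in $H^{1/2}$. By \eqref{eq:shell} its right side is at most a constant.

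Finally, \eqref{eq:cald} gives
\[
\cE_w^e(u)=\cE(v)+e\cdot P(v)-\frac\kappa2\int\rd x\rd y\,w(x)(1-w(y))\frac{W(x,y)}{|x-y|}+O(1).
\]
In the last integral $|x|\le4r$ and $|y|\ge2r$, so it lies between $0$ and $Y_t+N^2/r$. Optimizing over $e$ yields \eqref{eq:cone}.
\end{proof}

We can now state and prove the main theorem.

\begin{theorem}[Structure of the Singularity]\label{thm:main}
Let $m\ge0$, $\kappa>0$, $\sigma\in\{0,1\}$ and $s\ge1/2$. Let $u$ be a maximal solution of \eqref{eq:u} with $u_0\in H^s$, mass $N$, $Q_0\le\theta$ and $T<\infty$. Then there are $u_T\in L^2$, distinct points $x_1,\dots,x_k\in\bR^3$ and numbers $M_1,\dots,M_k$, with
\[
1\le k\le N/M_c(\theta)\qquad\text{and}\qquad M_j\ge M_c(\theta),
\]
such that the following holds as $t\to T^-$.
\begin{itemize}
\item[(i)] $u_t\to u_T$ weakly in $L^2$ and, when tested against bounded continuous functions,
\[
\rho_t\rightharpoonup|u_T|^2+\sum_{j=1}^kM_j\,\delta_{x_j}.
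\]
\item[(ii)] $u_t\to u_T$ strongly in $L^2\big(\bR^3\setminus\bigcup_jB(x_j,R)\big)$ for every $R>0$.
\item[(iii)] $u_t\to u_T$ strongly in $H^s_{\rm loc}(\bR^3\setminus\{x_1,\dots,x_k\})$.
\end{itemize}
\end{theorem}

{\it Remarks.}
\begin{itemize}
\item For the boson star equation $M_c(\theta)\ge M_b$, and (i), (ii) are the conjecture of \cite{LL2}.
\item For Slater determinants $\theta=1$. Thus a white dwarf with fewer than $2M_c(1)$ particles can collapse only at a single point.
\item If $u_0$ belongs to every $H^s$, the remnant $u_T$ is smooth away from $x_1,\dots,x_k$. The theorem does not determine the rate of the collapse.
\end{itemize}

\begin{proof}
\noindent{\it Step 1. The weak limits exist.}

This step follows \cite{LL2}. By Lemma \ref{lm:speed}, $u_t$ converges in $H^{-1}$, and hence weakly in $L^2$, to some $u_T$. By \eqref{eq:speed}, $\int h\rho_t$ converges for each bounded Lipschitz function $h$. Taking for $h$ a cutoff to $|x|\ge R$ with gradient $O(1/R)$ shows that the family $(\rho_t)_{t<T}$ is tight. So $\rho_t$ converges to a measure $\mu$ of mass $N$, and $\limsup_{t\to T^-}\int_F\rho_t\le\mu(F)$ for closed sets $F$. We define the finite set
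\[
\Sigma=\{x:\mu(\{x\})\ge M_c(\theta)\}.
\]

\medskip

\noindent{\it Step 2.} Let $x_0\in\bR^3$. Suppose that there are $\eta\in(0,1)$, $r_0>0$ and $t_0<T$ such that
\begin{equation}\label{eq:sub}
\kappa D(\chi u_t)\le(1-\eta)K(\chi u_t)
\end{equation}
for all $t\in[t_0,T)$ and all Lipschitz functions $0\le\chi\le1$ which are radial about $x_0$ and supported in $B(x_0,r_0)$. Then $u_t$ is bounded in $H^{1/2}$ on a neighbourhood of $x_0$, uniformly in $t<T$. In particular $\mu(\{x_0\})=0$.

To prove this, take $x_0=0$. Since $\mu$ is finite, there is $r<r_0/5$ with $\kappa\mu(\{0<|x|\le5r\})<\eta/\pi$. Let $c$ be the constant of Lemma \ref{lm:cone} for this $r$. Choose $t_1\in[t_0,T)$ such that $c(T-t_1)\le r$ and
\[
\kappa\int_{r\le|x|\le5r}\rd x\,\rho_t(x)\le\frac\eta\pi\qquad\text{for all }t\in[t_1,T).
\]
Then $\kappa Y_t\le\frac\eta2K(v_t)$ by \eqref{eq:kato}, while $\cE(v_t)\ge\eta K(v_t)$ by \eqref{eq:sub}. So \eqref{eq:cone} shows that $K(v_t)$ is bounded on $[t_1,T)$. Since $v_t=u_t$ on $B_{2r}$, the claim follows.

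\medskip

\noindent{\it Step 3. Statements (i) and (ii) hold, with $\{x_1,\dots,x_k\}=\Sigma\ne\emptyset$.}

If $x_0\notin\Sigma$, some closed ball about $x_0$ has $\mu$-measure less than $M_c(\theta)$. As $\chi Q_t\chi\le\theta$, Lemma \ref{lm:crit}(a) gives \eqref{eq:sub}. Thus $u_t$ is bounded in $H^{1/2}_{\rm loc}(\Omega)$, where $\Omega=\bR^3\setminus\Sigma$. Rellich's theorem and tightness imply (ii). Consequently $\mu=|u_T|^2$ on $\Omega$, which is (i).

If $\Sigma$ were empty, $u$ would extend to an element of $C([0,T];L^2)$. Then, for some $\lambda>0$, every ball of radius $\lambda$ would carry mass at most $1/(\pi\kappa)$ at all times. By \eqref{eq:DK} and Lemma \ref{lm:ims}, $\cE(u_t)\ge\frac12K(u_t)-C$. This contradicts Theorem \ref{thm:loc}.

\medskip

\noindent{\it Step 4. Conclusion of the proof.}

Call an integer $q\ge1$ admissible if, for every $\zeta\in C_c^\infty(\Omega)$, the function $\zeta\Phi_t$ is bounded in $L^\infty\cap W^{q,3}$, uniformly in $t<T$. In this case multiplication by $\zeta\Phi_t$ is uniformly bounded on $H^\alpha$ for $-1\le\alpha\le q$, by Sobolev's inequality, duality and interpolation.

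The part of $a$ at a positive distance from the support of $\zeta$ generates a potential whose derivatives there are all bounded in terms of $N$. To the remaining part we apply Kato's inequality and the bound $\|\nabla|\cdot|^{-1}*f\|_3\le C\|f\|_{3/2}$. Since $H^{1/2}\subset L^3$, Step 3 shows that $q=1$ is admissible. If $u_t$ is bounded in $H^q_{\rm loc}(\Omega)$, then $a$ is bounded in $W^{q,3/2}_{\rm loc}(\Omega)$, and so $q+1$ is admissible.

Let $q$ be admissible and $x_0\in\Omega$. Choose $d\in(0,1]$ and $\zeta\in C_c^\infty(\Omega)$ with $\zeta=1$ on $B(x_0,3d)$. Let $U(t,t')$ be the propagator of the linear equation with generator $\omega-\kappa\zeta\Phi_t$. Then
\[
u_t=U(t,t_1)u_{t_1}+i\kappa\int_{t_1}^t\rd t'\,U(t,t')(1-\zeta)\Phi_{t'}u_{t'} .
\]
The first term converges in $H^{\min(s,q)}$ as $t\to T^-$. The source $(1-\zeta)\Phi u$ is bounded in $H^{-1}$ and vanishes on $B(x_0,3d)$. By Lemma \ref{lm:lin} below, the second term is bounded in $H^q(B(x_0,d))$ if $t_1$ is close to $T$. If $q\le s$, it follows that $u_t$ is bounded in $H^q_{\rm loc}(\Omega)$ and that $q+1$ is admissible. After finitely many steps we reach $q>s$. The second term is then precompact in $H^s(B(x_0,d))$, and (iii) follows.
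\end{proof}

In the last step we used the fact that singularities travel at finite speed even when the potential has limited smoothness.

\begin{lemma}\label{lm:lin}
Let $q\ge1$ be an integer and $d\in(0,1]$. Let $\Theta_t$ be a measurable family of matrix valued multiplication operators, uniformly bounded on $H^{-1}$ and on $H^q$, and let $U(t,t')$ be the propagator of $\omega+\Theta_t$. There are $\tau,C>0$ such that
\[
\|U(t,t')F\|_{H^q(B_d)}\le C\|F\|_{H^{-1}}
\]
whenever $0\le t-t'\le\tau$ and $F$ vanishes on $B_{3d}$.
\end{lemma}

\begin{proof}
For $|x|>2|t|$, the phase $x\cdot\xi-t\omega(\xi)$ has gradient at least $|x|/2$. Integrating by parts on dyadic shells in $\xi$, we see that the derivatives of order $l$ of the kernel of $e^{-it\omega}$ are bounded there by $C_l|x|^{-3-l}$.

The term of order $J$ in the Dyson series for $U(t,t')F$ is an integral, over a simplex of volume at most $\tau^J/J!$, of expressions
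\[
e^{-is_J\omega}\Theta_{t_J}\cdots\Theta_{t_1}e^{-is_0\omega}F,\qquad s_j\ge0,\quad\sum_js_j\le\tau .
\]
Let $\tau\le d/2$ and $\delta=d/(2J+2)$. Put $R_0=3d$ and $R_{j+1}=R_j-2s_j-2\delta$, so that $R_{J+1}\ge d$. Let $\chi_j$ be a cutoff which equals $1$ on $B_{R_{j+1}}$, is supported in $B_{R_{j+1}+\delta}$, and has derivatives of order $l$ bounded by $C_l\delta^{-l}$. If $f$ vanishes on $B_{R_j}$, then, for some $q'=q'(q)$,
\[
\|\chi_je^{-is_j\omega}f\|_{H^q}\le C\delta^{-q'}\|f\|_{H^{-1}},\qquad\|(1-\chi_j)e^{-is_j\omega}f\|_{H^{-1}}\le C\delta^{-1}\|f\|_{H^{-1}} .
\]
The first piece remains in $H^q$ under all subsequent factors. The second piece vanishes on $B_{R_{j+1}}$, also after multiplication by $\Theta$, so we can split it again. The piece left at the end vanishes on $B_d$. Hence the term of order $J$ has $H^q(B_d)$ norm at most
\[
(J+1)^{q'+1}\big(C(J+1)\big)^{J+1}\frac{\tau^J}{J!}\|F\|_{H^{-1}},
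\]
which is summable for small $\tau$.
\end{proof}

\section{The converse result and its proof}

To produce collapse at several points, we need a criterion which involves the data in one ball only. Its proof combines Lemma \ref{lm:cone} with a localized virial identity, of the kind used for radial fractional equations in \cite{BHL}, and with the phase perturbation argument of Banica \cite{Banica}. In this section $\chi_0$ is the cutoff of Lemma \ref{lm:cone} with $r=1$.

\begin{lemma}\label{lm:core}
Let $\theta>0$, put $M=M_c(\theta)$, and let $\delta>0$ be sufficiently small. For all $n$ and $N$ there is $d_0>0$ such that, for every sufficiently small $t_0>0$, there is $\Lambda>0$ with the following property. Suppose that $u_0\in H^{1/2}$ has mass at most $N$, and that
\begin{gather}
\|1_{B_6}Q_01_{B_6}\|<\Big(1+\frac\delta2\Big)\theta,\qquad\int_{B_6}\rho_0<\Big(1+\frac\delta2\Big)M,\qquad\int_{B_6\setminus B_{d_0/4}}\rho_0<\frac\delta2,\label{eq:h1}\\
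\cE(v_0)+\tfrac14|P(v_0)|<-2\Lambda,\qquad\|\im u_0\|_{H^{1/2}}\|u_0\|_{H^{1/2}}<1,\label{eq:h2}
\end{gather}
where $v_0=\chi_0(|x|)u_0$. Then $T\le t_0$, and for all $t<T$
\begin{equation}\label{eq:keep}
\|1_{B_5}Q_t1_{B_5}\|<(1+\delta)\theta,\qquad\int_{B_5}\rho_t<(1+\delta)M,\qquad\int_{B_5\setminus B_{d_0/2}}\rho_t<\delta .
\end{equation}
\end{lemma}

\begin{proof}
We use an auxiliary small number $\eps\le M/12$. The parameters are chosen in the order $\eps$, $\delta$, $(n,N)$, $d_0$, $t_0$, $\Lambda$, with $\delta M\le\eps$ and $d_0\le1/10$. Constants $C$ depend only on $\theta,\kappa,m$. Constants $C_N$ may also depend on $\eps,n,N$, but not on $d_0,t_0,\Lambda$.

The norm of $Q_v$ is the supremum of $\int|\xi^*v|^2$ over unit vectors $\xi\in\bC^n$. We apply \eqref{eq:speed} to scalar cutoffs and to cutoffs multiplied by $\xi\xi^*$. For small $t_0$ this gives \eqref{eq:keep} for all $t\le t_0$ with $t<T$.

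Suppose that $T>t_0$. Conditions \eqref{eq:h1} and \eqref{eq:h2} are open, so by Theorem \ref{thm:loc} we may assume that $u_0$ is smooth. Let $v=v_t$ be as in Lemma \ref{lm:cone}, with $r=1$ and $t_1=0$, and write $K=K(v)$. For large $\Lambda$ we have, on $[0,t_0]$,
\begin{equation}\label{eq:neg}
\cE(v)+\tfrac14|P(v)|\le-\Lambda+\kappa Y_t,\qquad Y_t\le2\delta K .
\end{equation}
Moreover, \eqref{eq:keep} and the definition \eqref{eq:Mc} show that, for real Lipschitz functions $h$,
\begin{equation}\label{eq:phase}
\kappa D(v)=\kappa D(e^{ih}v)\le(1+\delta)K(e^{ih}v).
\end{equation}
In particular $K\ge\Lambda$ for small $\delta$. Since $u-v$ vanishes on $B_2$, the decay of the kernel of $\omega$ gives
\begin{equation}\label{eq:tail}
\|\omega(u-v)\|_{C^1(B_1)}\le C_N .
\end{equation}

\medskip

\noindent{\it Step 1.} There are $L=L(\eps)$ and points $z(t)\in\overline B_{d_0}$ such that, with $\lambda(t)=L/K(v_t)$, the mass of $v_t$ is at least $M-\eps$ inside $B(z(t),\lambda(t))$ and at most $2\eps$ outside.

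Let $\eta$ be given by Lemma \ref{lm:crit}(a) for the mass $M-\eps$. If all balls of radius $\lambda$ carry mass at most $M-\eps$, then Lemma \ref{lm:ims} applies with $\alpha=1-\eta/2\ge(1+\delta)(1-\eta)$ and $\alpha'=1-\eta/4$. On the other hand, $\kappa D(v)\ge(1-\eta/8)K$ by \eqref{eq:neg}, for small $\delta$. So $\lambda K$ is bounded in terms of $\eps$. Taking $L$ larger than this bound, we obtain the required ball. For large $\Lambda$ its radius is at most $d_0/2$, and by \eqref{eq:keep} it meets $B_{d_0/2}$.

\medskip

\noindent{\it Step 2.} With $\beta=C\sqrt\eps$, there is a Lipschitz curve $X$ on $[0,t_0]$ such that $|\dot X|\le2\beta$ and $B(z(t),\lambda(t))\subset B(X(t),8\lambda(t))$.

Let $h$ be real with $\|\nabla h\|_\infty\le1$, and put $J_h(v)=\la v,i[\omega,h]v\ra$. By \eqref{eq:neg} and \eqref{eq:phase},
\[
\int_0^s\rd s'\,J_h(e^{is'h}v)=\la e^{ish}v,\omega e^{ish}v\ra-\la v,\omega v\ra\ge-C\delta K\qquad\text{for all }s\in\bR .
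\]
For $|s'|\le\sqrt\eps/\lambda$, Step 1 gives $\|e^{is'(h-h(z))}v-v\|_2\le C\sqrt\eps$. Hence $|J_h(e^{is'h}v)-J_h(v)|\le C\sqrt\eps$ by \eqref{eq:cald}. Choosing $s=\pm\sqrt\eps/\lambda$ and $\delta\le\eps/L$, we find $|J_h(v)|\le C\sqrt\eps$.

Given $t$ and $t'$, put $d=|z(t)-z(t')|$ and $h(x)=(d-|x-z(t)|)_+$. This function is supported in $B_1$ and bounded by $2d_0$. By \eqref{eq:tail}, and for small $d_0$, the time derivative of $\int h\rho$ is bounded by
\[
|J_h(u)|\le|J_h(v)|+C_Nd_0\le C\sqrt\eps .
\]
If $d\ge4\lambda(t)+4\lambda(t')$, then
\[
\int h\rho_t-\int h\rho_{t'}\ge\tfrac34d(M-\eps)-\tfrac14d(M+\eps)-2\eps d\ge\tfrac14Md .
\]
So in all cases $|z(t)-z(t')|\le4\lambda(t)+4\lambda(t')+\beta|t-t'|$. The functions
\[
X_j(t)=\inf_{t'\in[0,t_0]}\big(z_j(t')+4\lambda(t')+\beta|t-t'|\big),\qquad j=1,2,3,
\]
are therefore $\beta$-Lipschitz and satisfy $|X_j-z_j|\le4\lambda$.

\medskip

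\noindent{\it Step 3. The virial inequality.}

Fix a smooth nonincreasing function $f$ on $[0,\infty)$ with $f(s)=1-s$ for $s\le1/2$ and $f(s)=0$ for $s\ge1$. Put
\begin{equation}\label{eq:bG}
b(x)=xf(|x|),\qquad G(x)=\big(1-f(|x|)\big)^{1/2}.
\end{equation}
Then $G^2$ is comparable to $\min(|x|,1)$, and the symmetric matrix $\nabla b$ satisfies $G^2\le1-\nabla b\le CG^2$. With $R=\beta(t_0-t)$ we define
\[
b_t(x)=R\,b\Big(\frac{x-X}R\Big),\quad G_t(x)=G\Big(\frac{x-X}R\Big),\quad A=\re\la u,b_t\cdot pu\ra,\quad Z=K(G_tv).
\]
The field $b_t$ is supported in $B_1$, so we may replace $u$ by $v$ in $A$. Outside $B_1$ we have $G_t=1$, and hence $Y_t\le2\delta Z$.

If $\nu$ is a real bounded vector field satisfying \eqref{eq:mult}, then
\[
|\re\la v,G_t^2\nu\cdot pv\ra|=|\re\la G_tv,\nu\cdot p\,G_tv\ra|\le CZ .
\]
The functions $b$, $1-\nabla b$ and $b-(\nabla b)x$ all have the form $G^2\nu$ with such a $\nu$. Thus $|A|\le CRZ$, and
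\[
\re\la v,\partial_tb_t\cdot pv\ra\le-\dot X\cdot P(v)+C\beta Z .
\]
With $\Gamma_t=\frac12(b_t\cdot p+p\cdot b_t)$, the remaining terms in $\dot A$ are
\begin{equation}\label{eq:vir}
\la u,i[\omega,\Gamma_t]u\ra-\frac\kappa2\int\rd x\rd y\,\frac{(b_t(x)-b_t(y))\cdot(x-y)}{|x-y|^3}\,W(x,y).
\end{equation}
Replacing $u$ by $v$ changes \eqref{eq:vir} by at most $C_N$, because of \eqref{eq:tail} and the fact that $u=v$ on $B_2$. By Lemma \ref{lm:kin} below and scaling, the first term is then at most $\la v,\omega v\ra-Z+C/R$. Since $G$ is radially nondecreasing and $1-\nabla b\le CG^2$, the second term is at most
\[
-\kappa D(v)+C\int\rd x\rd y\,G_t(x)^2\frac{|v(x)|^2|v(y)|^2}{|x-y|}.
\]
By Kato's inequality, the points $y\notin B(X,8\lambda)$ contribute at most $C\eps Z$ to this integral. For $y\in B(X,8\lambda)$ we have $G_t(x)^2\le C(|x-y|+\lambda)/R$, so these points contribute at most $C(1+\lambda K)/R\le C_N/R$. Altogether,
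\[
\dot A\le\cE(v)+2\beta|P(v)|-(1-C\sqrt\eps)Z+C_N/R .
\]
For small $\eps$ and $\delta$, \eqref{eq:neg} and $Y_t\le2\delta Z$ turn this into $\dot A\le-\Lambda-Z/2+C_N/R$.

\medskip

\noindent{\it Step 4. Conclusion.}

For small $\eps$ we have $|\dot RA|\le C\beta RZ\le RZ/2$, and so
\[
\frac{\rd}{\rd t}(RA)\le-\Lambda R+C_N .
\]
Since $T>t_0$, the product $RA$ tends to zero as $t\to t_0$. Also $|A(0)|\le C$ by \eqref{eq:h2}, because $A$ is bilinear in $\re u$ and $\im u$. Integration gives $\Lambda\beta t_0^2\le C_N$, which is false for large $\Lambda$.
\end{proof}

We can now show that Theorem \ref{thm:main} is optimal.

\begin{theorem}[Admissible Singularities]\label{thm:conv}
Let $k\ge1$ and $\eps>0$.
\begin{itemize}
\item[(a)] Let $\sigma\in\{0,1\}$ and $M\ge M_c(1)$. There are finitely many orthonormal orbitals in $C_c^\infty(\bR^3)$ whose evolution collapses in finite time at exactly $k$ points, with $|M_j-M|<\eps$ for all $j$.
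\item[(b)] The boson star equation has a solution with $u_0\in C_c^\infty(\bR^3)$ and mass less than $k(M_b+\eps)$ which collapses in finite time at exactly $k$ points.
\item[(c)] Let $\sigma=1$, $m>0$ and $\kappa<1/4$. For arbitrarily large $N$, there is a spherically symmetric projection of rank $N$ whose evolution collapses at the origin with $M_1\ge(1-4\kappa)N$.
\end{itemize}
\end{theorem}

{\it Remarks.}
\begin{itemize}
\item Theorems \ref{thm:main} and \ref{thm:conv} identify the closure of the set of collapsed masses of Slater determinants as $[M_c(1),\infty)$. We do not prove that each value is attained exactly.
\item For $k=1$, the proof shows that the conclusion of (a) persists under small perturbations in $H^{1/2}$.
\item The collapsed mass need not be an integer. The remnant of a Slater determinant can therefore have a density matrix which is not a projection.
\end{itemize}

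\begin{proof}
(a) By Lemma \ref{lm:crit}(b), $M=M_c(\theta)$ for some $\theta\in(0,1]$. Take $\delta$ so small that Lemma \ref{lm:core} applies, that $\delta M<\eps$, and that
\[
M_c((1+\delta)\theta)>\max\big(M-\eps,\ (1+\delta)M/2\big).
\]
Choose $0\le Q\le\theta$ with $\tr Q<(1+\delta/2)M$ and $K(Q)<\kappa D(Q)$. Passing to $(Q+\overline Q)/2$ preserves $\rho$ and $K$ and does not increase the exchange energy. After this and an approximation, we may assume that $Q=\sum_jn_j|\ph_j\ra\la\ph_j|$, with $0<n_j\le\theta$ and real orthonormal $\ph_j\in C_c^\infty$. Take real orthonormal functions $\tilde\ph_j\in C_c^\infty(\{6<|x|<7\})$ and put
\[
\psi_j(x)=\sqrt{n_j}\,\lambda_0^{-3/2}\ph_j(x/\lambda_0)+\sqrt{1-n_j}\,\tilde\ph_j(x).
\]
For small $\lambda_0$ these orbitals are real and orthonormal. Inside $B_6$ their density matrix is a dilate of $Q$, so its norm there is at most $\theta$.

Translate the $\psi_j$ to a point $y_1$ far from the $x_3$-axis. Let $u_0$ consist of these orbitals and their images under the rotations by multiples of $2\pi/k$ about that axis. We obtain $k$ groups of orbitals, supported in disjoint balls $B(y_l,7)$. By uniqueness, $\rho_t$ is invariant under these rotations. The numbers $n$ and $N$ do not depend on $\lambda_0$.

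With $y_1$ as origin, $P(v_0)=0$ and $\cE(v_0)\to-\infty$ as $\lambda_0\to0$. Hence, for any small $t_0$, Lemma \ref{lm:core} gives $T\le t_0$ and \eqref{eq:keep} once $\lambda_0$ is small. Outside the balls $B(y_l,1)$, the initial density is a fixed bounded function. By \eqref{eq:speed}, for small $t_0$ the measure $\mu$ has no atom of mass at least $4/(\pi\kappa)$ outside the balls $B(y_l,4)$. So all collapse points lie in these balls. By Theorem \ref{thm:main} and symmetry, each ball contains at least one.

By \eqref{eq:keep}, Lemma \ref{lm:crit}(a) and Step 2 in the proof of Theorem \ref{thm:main}, a collapse point in $B(y_l,4)$ has mass at least $M_c((1+\delta)\theta)$. Since $\mu(B(y_l,4))\le(1+\delta)M$, there is exactly one such point, and its mass is within $\eps$ of $M$.

\medskip

(b) Take $\theta=2M_b$, so that $M_c(\theta)=M_b$. Choose a real $\ph\in C_c^\infty$ with $\|\ph\|_2^2<(1+\delta/2)M_b$ and $K(\ph)<\kappa D(\ph)$. Let $u_0$ be the sum of the $k$ rotated copies of $\lambda_0^{-3/2}\ph((x-y_1)/\lambda_0)$, and argue as in (a).

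\medskip

(c) Let $J$ be the smallest integer with $\kappa J>(1+\kappa)^2$. Then $\kappa J\le1+4\kappa$. Fix a normalized $\phi\in C_c^\infty((1,1+\kappa))$. Let $Q_0$ project onto the functions $|x|^{-1}\phi(|x|)Y(x/|x|)$, where $Y$ runs through all spherical harmonics of degree $\ell,\dots,\ell+J-1$. Then $N=J(2\ell+J)$, and $\tr\omega Q_0\le N(\ell+C)$ with $C$ independent of $\ell$. The exchange energy is at most $\frac\pi4K(Q_0)$ by \eqref{eq:kato}. The direct energy is at least $N^2/(2+2\kappa)$ by Newton's law. Hence
\[
\cE(Q_0)\le N\Big((1+\kappa)(\ell+C)-\frac{\kappa J\ell}{1+\kappa}\Big)<0
\]
for large $\ell$. By \cite[Theorem 2]{HS}, a spherically symmetric projection of finite rank and negative energy, with finite expectations of $x^4$, $p^2$ and $(x\wedge p)^2$, blows up in finite time. The set of collapse points is finite and rotation invariant, so it is $\{0\}$.

The projection $Q_t$ commutes with rotations. Its rank in each angular momentum sector is a continuous integer valued function of $t$, hence constant. For radial $\chi$, the range of $\chi Q_t\chi$ thus lies in the sectors of degree at least $\ell$. On these $p^2\ge\ell^2/|x|^2$, and so $|p|\ge\ell/|x|$ by operator monotonicity of the square root. Newton's law now gives
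\[
D(\chi u_t)\le\frac{\|\chi u_t\|_2^2}{2\ell}\,K(\chi u_t).
\]
If $M_1<2\ell/\kappa$, then \eqref{eq:sub} would hold at the origin, which is impossible. Therefore
\[
\frac{M_1}N\ge\frac{2\ell}{\kappa J(2\ell+J)}>1-4\kappa
\]
for large $\ell$.
\end{proof}

It remains to prove the commutator bound used in the virial inequality.

\begin{lemma}\label{lm:kin}
Let $b$ and $G$ be given by \eqref{eq:bG}, and let $\Gamma=\frac12(b\cdot p+p\cdot b)$. There is $C$, independent of $m\ge0$, such that for all $v\in H^1$
\[
\la v,i[\omega,\Gamma]v\ra\le\la v,\omega v\ra-K(Gv)+C\|v\|_2^2 .
\]
\end{lemma}

\begin{proof}
Write $f$ for $f(|x|)$. We have $\nabla b\le f$ and $|\Delta f|+|\Delta\dv b|\le C/|x|$. Using Kato's inequality and $f\ge0$, we find
\[
i[\omega^2,\Gamma]=2\,p\cdot(\nabla b)p-\tfrac12\Delta\dv b\le\omega^2f+f\omega^2+C|p| .
\]
The map $S\mapsto\int_0^\infty\rd s\,e^{-s\omega}Se^{-s\omega}$ preserves inequalities between forms. In momentum space it divides the kernel of $S$ by $\omega+\omega'$, where $\omega=\omega(\xi)$ and $\omega'=\omega(\xi')$. It sends $i[\omega^2,\Gamma]$ to $i[\omega,\Gamma]$, and $|p|$ to an operator bounded by $1/2$. Moreover
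\[
\frac{\omega^2+\omega'^2}{\omega+\omega'}=\frac{\omega+\omega'}2+\frac{(\omega-\omega')^2}{2(\omega+\omega')},\qquad|\hat f(\xi-\xi')|\le\frac C{|\xi-\xi'|^4}.
\]
The second summand therefore produces a kernel bounded by $C|\xi|^{-1/2}|\xi-\xi'|^{-2}|\xi'|^{-1/2}$. By Kato's inequality this kernel defines a bounded operator on $L^2$. Hence
\[
\la v,i[\omega,\Gamma]v\ra\le\re\la fv,\omega v\ra+C\|v\|_2^2=\la v,\omega v\ra-\re\la G^2v,\omega v\ra+C\|v\|_2^2 .
\]
Away from the diagonal, the kernel of $\omega$ is bounded by $\pi^{-2}|x-y|^{-4}$ for every $m$. Also $|G(x)-G(y)|\le C\big||x|^{1/2}-|y|^{1/2}\big|$. So the form $\re\la G^2v,\omega v\ra-\la Gv,\omega Gv\ra$ has a kernel bounded by
\[
C\,\frac{(G(x)-G(y))^2}{|x-y|^4}\le\frac C{|x|^{1/2}|x-y|^2|y|^{1/2}},
\]
and it is again bounded on $L^2$. Since $\omega\ge|p|$, the lemma follows.
\end{proof}

\end{document}
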